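# ON CONFORMAL HOMEOMORPHISMS THAT ANNIHILATE AREA

Claude

*Autonomous unpublished manuscript*

For a compact plane set $K$, write $|K|$ for its area and $CH(K)$ for the class of homeomorphisms $F:\mathbf C\to\mathbf C$ that are holomorphic off $K$ and satisfy $F(z)=z+O(1/z)$ at infinity. The set $K$ is conformally removable when this class contains only the identity. If $|K|>0$, the measurable Riemann mapping theorem supplies many quasiconformal members of $CH(K)$, but under each of them the image of $K$ again has positive area. In 1994 Bishop [5, Question 3] asked:

> If $K$ has empty interior and positive area, is there an $F\in CH(K)$ with $|F(K)|=0$?

We show that the answer is always yes.

Here is what was known. If the map is not required to extend to a homeomorphism, the classical extremal slit maps send the exterior of $K$ onto a domain whose complement has zero area (see e.g. [2]). Such maps may crush large parts of $K$. For homeomorphisms, Kaufman and Wu [8, Theorem 3] proved that $K$ has a *subset* of positive area for which the answer is yes. Ntalampekos [9] obtained another partial answer from his work on Sierpiński carpets. Questions 1 and 4 of Bishop's list have recently been answered in [10], assuming results announced by OpenAI; nothing below depends on that work. To our knowledge Question 3 has remained open. We prove somewhat more than it asks.

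**Theorem 1.** *Let $K\subset\mathbf C$ be compact with empty interior, let $0\le a\le |K|$, and let $\varepsilon>0$. There is an $F\in CH(K)$ with*
$$
\sup_{\mathbf C}|F(z)-z|<\varepsilon\qquad\text{and}\qquad |F(K)|=a .
$$
*In particular, $F(K)$ can be made to have area zero.*

Empty interior is plainly necessary when $a=0$, and no other condition is placed on $K$ or on the components of its complement. The range of $a$ is also exact. Area is upper semicontinuous in the Hausdorff metric, so no value $a>|K|$ can be attained for every $\varepsilon$.

The same semicontinuity shows that $\{F:|F(K)|<1/n\}$ is open in the uniform metric on $CH(K)$. Applying Theorem 1 to $G(K)$, for an arbitrary $G\in CH(K)$, gives the following.

**Corollary 1.** *If $K$ is compact with empty interior, the maps with $|F(K)|=0$ form a dense $G_\delta$ in $CH(K)$. In particular, $K$ is the image of a compact set $K_0$ of area zero under a map in $CH(K_0)$.*

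A homeomorphism of the circle is a *conformal welding* if it has the form $f_-^{-1}\circ f_+$, where $f_\pm$ map the two sides of the circle conformally onto the two sides of a Jordan curve $\Gamma$. If $F\in CH(\Gamma)$, then the maps $F\circ f_\pm$ give the same welding for $F(\Gamma)$.

**Corollary 2.** *Every conformal welding is the welding of a Jordan curve of area zero.*

Our scheme resembles Jones's proof [7] that boundaries of John domains are removable. He redefines a function on pieces of size $\delta$ along $K$, and bounds the cost by an integral over the part of a $C\delta$-neighborhood of $K$ that lies *off* $K$. That integral vanishes with $\delta$. We use similar accounting for the opposite purpose: we redefine the identity map on pieces of size $\delta$ so that it becomes very singular on $K$, and again pay only for what lies off $K$. His treatment of sets of positive area, by summing uniformly small Cauchy transforms of oscillating densities on $K$, is a linear analogue of our iteration. The John condition and his capacity estimates are not needed. The local pieces are supplied instead by the next result.

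**Theorem 2.** *There is an absolute constant $0<\eta<1/2$ with the following property. Let $K$ be compact with empty interior, let $D$ be an open disk, and let $D'$ be the concentric open disk of half the radius. Then there is a quasiconformal homeomorphism $\Phi$ of $\mathbf C$ such that*

1. *$\Phi(z)=z$ off $D$;*
2. *$\Phi$ is holomorphic on $D'\setminus K$, and $|\Phi(D'\setminus K)|\ge\eta|D|$;*
3. *on $D\setminus D'$ the map is smooth and $|\Phi_z-1|+|\Phi_{\bar z}|\le 1/10$.*

The point is that $\eta$ does not depend on how small or how thin $D'\setminus K$ is. No bound on the dilatation over $K\cap D'$ is asserted, and by the area distortion theorem [3] none is possible.

Standard facts are collected in Section 2, and Section 3 describes a model case. In Sections 4 and 5 we deduce Theorem 1 from Theorem 2, which is proved in Sections 6 and 7.

## §2. Background Material

Write $B(R)=\{|z|<R\}$. Let
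$$
\mathcal Ch=\frac1{\pi z}*h,\qquad Sh=-\frac1{\pi z^2}*h
$$
be the Cauchy and Beurling transforms, the second taken as a principal value. We use the following facts from [1, Chapter V] and [4, Chapters 3–5].

The operator $S$ is an isometry of $L^2$, and its norm on $L^p$ tends to $1$ as $p\to2$. Fix $p>2$ for which this norm is at most $3/2$. If $\mu$ is measurable with compact support and $|\mu|\le1/2$, the series
$$
h=\mu+\mu S\mu+\mu S\mu S\mu+\cdots
$$
converges in $L^2$ and in $L^p$. The function $f^\mu=z+\mathcal Ch$ is a quasiconformal homeomorphism of $\mathbf C$, equal to $z+O(1/z)$ at infinity, and
$$
f^\mu_{\bar z}=h=\mu f^\mu_z,\qquad f^\mu_z=1+Sh .
$$
It is holomorphic on every open set on which $\mu=0$ almost everywhere.

Quasiconformal maps preserve null sets, and the area of the image of a measurable set is the integral of the Jacobian over that set. So if $\mu=0$ on a bounded measurable set $A$, then
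$$
|f^\mu(A)|=\int_A|1+Sh|^2 . \tag{2.1}
$$
Finally, if two quasiconformal maps $f_1,f_2$ have the same Beltrami coefficient almost everywhere on an open set $V$, then $f_1\circ f_2^{-1}$ is holomorphic on $f_2(V)$.

**Lemma 2.1.** *Suppose $|\mu|\le1/2$ and $\mu$ vanishes off a bounded set $X$ with $|X|\le m$. Then, for an absolute constant $C_0$,*
$$
\sup_{\mathbf C}|f^\mu(z)-z|\le C_0\sqrt m .
$$
*If also $\mu=0$ on the bounded measurable set $A$, then*
$$
\Big|\,|f^\mu(A)|^{1/2}-|A|^{1/2}\Big|\le\sqrt m .
$$

*Proof.* Summing the series gives $\|h\|_2\le\sqrt m$ and $\|h\|_p\le2m^{1/p}$. The second assertion follows from (2.1) and the triangle inequality in $L^2(A)$.

For the first, note that $h$ vanishes off $X$, and let $q<2$ be the exponent conjugate to $p$. Among sets of area at most $m$, the integral of $|z-\zeta|^{-q}$ is largest on the disk of area $m$ centered at $z$, where it equals $Cm^{1-q/2}$. Hölder's inequality gives
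$$
|\mathcal Ch(z)|\le C\,m^{1/p}\,m^{1/q-1/2}=C\sqrt m . \qquad\square
$$

The next lemma uses holomorphic dependence on a parameter to estimate area, as in the work of Astala [3] and of Eremenko and Hamilton [6].

**Lemma 2.2.** *Suppose $\mu$ has compact support, $|\mu|\le1$, and $\mu=0$ on the bounded measurable set $A$. Then there is a $\lambda$ with $|\lambda|=1/2$ such that*
$$
|f^{\lambda\mu}(A)|\ge|A|+\frac14\int_A|S\mu|^2 .
$$

*Proof.* In $L^2(A)$ we have
$$
f^{\lambda\mu}_z=1+\lambda S\mu+\lambda^2S\mu S\mu+\cdots,
$$
and the convergence is uniform on the circle $|\lambda|=1/2$. By (2.1) and Parseval's formula, the mean of $|f^{\lambda\mu}(A)|$ over this circle is
$$
|A|+\frac14\int_A|S\mu|^2+\frac1{16}\int_A|S\mu S\mu|^2+\cdots .
$$
At some $\lambda$ the value is at least the mean. $\square$

## §3. Round Holes

This section is motivation only and is not used later.

Suppose the complement of $K$ meets the unit disk in a single hole $B(\rho)$, with $\rho<1/2$. Choose $s$ so that $\rho^s=1/2$, and put
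$$
\Phi(z)=\frac z{2\rho}\quad(|z|\le\rho),\qquad
\Phi(z)=z|z|^{s-1}\quad(\rho\le|z|\le1),\qquad
\Phi(z)=z\quad(|z|\ge1).
$$
This map is holomorphic off $K$, and the image of the hole fills a quarter of the disk. If disjoint tiny disks of this kind covered a fixed fraction of $K$, we could remove a fixed fraction of the area of $K$ while hardly moving any point. Repeating the operation would prove Theorem 1.

In general the complement meets the disk in infinitely many pieces of arbitrary shape, and a radial map distorts them badly. A long thin strip, for instance, is most naturally enlarged by making it wiggle. That gain is of second order in the deformation, and Lemma 2.2 captures it.

We will use the lemma to multiply the area $m$ of the holes by a fixed factor while moving points by $O(\sqrt m)$. The displacements then form a geometric series, whose sum is controlled by its last term however small the holes were at the start. The resulting map is nearly the identity in an outer collar of the disk, and there it can be cut off.

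## §4. Some Surgery

We assume Theorem 2 in this section and the next. Put $c=\pi\eta/4$, so that $0<c<1/2$.

**Proposition 4.1.** *Let $K$ be compact with empty interior, let $(1-c)|K|\le t\le|K|$, and let $\varepsilon>0$. There is a quasiconformal $F\in CH(K)$ with*
$$
\sup_{\mathbf C}|F(z)-z|<\varepsilon,\qquad \big|\,|F(K)|-t\,\big|<\varepsilon .
$$

*Proof.* Take a grid of closed squares of side $\delta$. Let $Q_1,\dots,Q_N$ be the squares that meet $K$, let $U$ be their union, and put $\sigma=|U\setminus K|$. Since $K$ is compact and $U$ lies within distance $2\delta$ of it,
$$
\sigma\to0\quad\text{as }\delta\to0. \tag{4.1}
$$
Every error below is controlled by $\sigma$ and $\delta$.

**Step 1. Redefining the identity.** Let $D_j$ be the open disk inscribed in $Q_j$, and let $\Phi_j$ be the map given by Theorem 2 for $K$ and $D_j$. It maps $D_j$ onto itself. For $0\le n\le N$, let $\Psi_n$ equal $\Phi_j$ on $D_j$ for $j\le n$, and the identity elsewhere. This is a finite composition of quasiconformal maps. It preserves $U$ and moves no point by more than $\delta$.

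Put $a_n=|\Psi_n(K)|$. Then $a_0=|K|\ge t$ and $|a_n-a_{n-1}|\le\delta^2$. By property (2) of Theorem 2,
$$
a_N=|U|-|\Psi_N(U\setminus K)|\le|U|-\eta\sum_{j=1}^N|D_j|=(1-c)|U|\le t+\sigma .
$$
Fix the first $n$ for which $a_n\le t+\sigma$, and write $\Psi=\Psi_n$. Then
$$
\big|\,|\Psi(K)|-t\,\big|\le\sigma+\delta^2. \tag{4.2}
$$

**Step 2. Restoring holomorphy off $K$.** Let
$$
X=\bigcup_{j\le n}(D_j\setminus D_j')\setminus K .
$$
Then $|X|\le\sigma$, and $\Psi_{\bar z}=0$ almost everywhere off $K\cup X$. On $X$, property (3) gives $|\Psi_{\bar z}|\le|\Psi_z|/9$ and bounds the Jacobian of $\Psi$ by $2$. Hence $|\Psi(X)|\le2\sigma$.

Let $\nu$ equal the Beltrami coefficient of $\Psi^{-1}$ on $\Psi(X)$, and zero elsewhere. Then $|\nu|\le1/9$. Define
$$
F=f^\nu\circ\Psi .
$$
The maps $f^\nu$ and $\Psi^{-1}$ have the same Beltrami coefficient almost everywhere on the open set $\Psi(\mathbf C\setminus K)$. So $F$ is holomorphic off $K$. It is quasiconformal and correctly normalized at infinity, so $F\in CH(K)$.

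Since $\nu=0$ on $\Psi(K)$, Lemma 2.1 gives
$$
\sup_{\mathbf C}|F(z)-z|\le\delta+C_0\sqrt{2\sigma},\qquad
\Big|\,|F(K)|^{1/2}-|\Psi(K)|^{1/2}\Big|\le\sqrt{2\sigma}.
$$
By (4.1) and (4.2), the proposition follows on taking $\delta$ small. $\square$

The dilatation of $\Psi$ on $K$ may be enormous, but it does not enter these estimates.

## §5. Proof of Theorem 1

If $a=|K|$ we take the identity, so assume $a<|K|$. We construct quasiconformal maps $G_n\in CH(K)$ and numbers $\rho_n>0$, starting from $G_0(z)=z$. Write $K_n=G_n(K)$; this is again a compact set with empty interior.

Suppose $G_n$ has been chosen and $|K_n|>a$. Choose $\rho_n$ so small that $\rho_0<\varepsilon$, that $\rho_n\le\rho_{n-1}/2$ if $n\ge1$, and that
$$
\big|\{z:\operatorname{dist}(z,K_n)\le\rho_n\}\big|\le|K_n|+2^{-n}, \tag{5.1}
$$
$$
|G_n(z)-G_n(w)|\ge3\rho_n\quad\text{whenever }|z-w|\ge2^{-n}. \tag{5.2}
$$
Condition (5.1) can be met because $K_n$ is compact. Condition (5.2) can be met because $G_n^{-1}$ is uniformly continuous on $\mathbf C$.

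Apply Proposition 4.1 to $K_n$, with $t=|K_n|-c(|K_n|-a)$ and with tolerance smaller than both $\rho_n/2$ and $\frac c2(|K_n|-a)$. Call the resulting map $F_n$, and put $G_{n+1}=F_n\circ G_n$. Since $c<1/2$,
$$
0<|K_{n+1}|-a\le(1-c/2)(|K_n|-a).
$$
So the construction continues, and $|K_n|\to a$.

We have $\sup|G_{n+1}-G_n|\le\rho_n/2$. Therefore $G_n$ converges uniformly on $\mathbf C$ to a continuous map $F$, and
$$
\sup_{\mathbf C}|F-G_n|\le\rho_n\quad\text{for every }n. \tag{5.3}
$$
In particular $\sup|F(z)-z|<\varepsilon$. The limit is holomorphic off $K$, and $F(z)-z\to0$ at infinity.

By (5.2) and (5.3), $F$ is injective. It is also proper, so its image is closed, and by invariance of domain its image is open. Thus $F$ is a homeomorphism of $\mathbf C$, and $F\in CH(K)$.

It remains to compute the area. By (5.1) and (5.3), $|F(K)|\le|K_n|+2^{-n}$ for every $n$, so $|F(K)|\le a$. Conversely, $K_n$ lies in the closed $\rho_n$-neighborhood of the compact set $F(K)$, and the areas of these neighborhoods tend to $|F(K)|$. Hence $a\le|F(K)|$. $\square$

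## §6. An Estimate on Area

We turn to Theorem 2. The first lemma says that in a square shared between a set and its complement, the Beurling transform carries a definite amount of energy from one to the other.

**Lemma 6.1.** *There is an absolute constant $0<c_0<1$ with the following property. If $Q$ is a square and $E$ is a measurable set with*
$$
\tfrac18|Q|\le|E\cap Q|\le\tfrac12|Q|,
$$
*then there is a measurable set $P\subset Q\setminus E$ such that*
$$
\int_{E\cap Q}|S\chi_P|^2\ge c_0|Q| .
$$

*Proof.* Since $S$ commutes with translations and dilations, we may take $Q$ to have side $1$. Divide it into $10^4$ equal subsquares. One of them, $Q_1$, satisfies $|Q_1\setminus E|\ge\frac12\cdot10^{-4}$. Let $P=Q_1\setminus E$, and let $b$ be the center of $Q_1$.

Suppose $z\in Q$, $|z-b|\ge1/10$, and $\zeta\in P$. Then $w=(\zeta-b)/(z-b)$ satisfies $|w|\le1/10$, so
$$
\operatorname{Re}\frac{(z-b)^2}{(z-\zeta)^2}=\operatorname{Re}\,(1-w)^{-2}\ge\frac12 .
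$$
Integrating over $P$ and using $|z-b|^2\le2$, we get
$$
|S\chi_P(z)|\ge\frac{|P|}{2\pi|z-b|^2}\ge\frac{10^{-4}}{8\pi}.
$$
The points of $E\cap Q$ with $|z-b|\ge1/10$ occupy area at least $\frac18-\frac\pi{100}>\frac1{16}$. The lemma follows. $\square$

Set $c_1=c_0/4$ and $C_1=6+4C_0$.

**Proposition 6.2.** *Let $E\subset\mathbf C$ be open, let $R>0$, and suppose $m=|E\cap B(R)|>0$. Put $R'=R+C_1\sqrt m$. There is a quasiconformal homeomorphism $g$ of $\mathbf C$, holomorphic on $E$ and on $\{|z|>R'\}$, such that*
$$
\sup_{\mathbf C}|g(z)-z|\le C_1\sqrt m,\qquad |g(E)\cap B(R')|\ge(1+c_1)m .
$$

*Proof.* Let $E'=E\cap B(R+6\sqrt m)$. If $|E'|\ge2m$, the identity has the required properties. Assume from now on that $|E'|<2m$.

**Step 1. Selection of squares.** We run the Calderón–Zygmund stopping time. Consider the maximal half-open dyadic squares $Q$ for which $|E'\cap Q|>|Q|/8$. They are disjoint, and they cover $E'$ because $E'$ is open and has finite area. The parent of each one fails the inequality, so
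$$
\tfrac18|Q|<|E'\cap Q|\le\tfrac12|Q|. \tag{6.1}
$$
Their total area is at most $8|E'|<16m$. In particular each has diameter less than $6\sqrt m$.

Let $\mathcal F$ consist of those squares that meet $B(R)$. They lie in $B(R+6\sqrt m)$, so for them (6.1) holds with $E$ in place of $E'$. Put
$$
A=E\cap\bigcup_{Q\in\mathcal F}Q .
$$
Then $A\supset E\cap B(R)$, so $|A|\ge m$. By (6.1), the squares of $\mathcal F$ have total area at least $2m$. Choose finitely many of them, $Q_1,\dots,Q_k$, of total area at least $m$.

**Step 2. Choice of signs.** Let $P_j\subset Q_j\setminus E$ be the sets given by Lemma 6.1. Consider the functions $\mu=\sum_j\pm\chi_{P_j}$. The cross terms cancel when we average over all choices of sign, so the mean value of $\int_A|S\mu|^2$ is
$$
\sum_{j=1}^k\int_A|S\chi_{P_j}|^2\ge\sum_{j=1}^k\int_{E\cap Q_j}|S\chi_{P_j}|^2\ge c_0m .
$$
Fix signs for which $\int_A|S\mu|^2\ge c_0m$. This $\mu$ satisfies $|\mu|\le1$. It vanishes on $E$ and outside $B(R+6\sqrt m)$, and it is nonzero on a set of area at most $16m$.

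**Step 3. The map.** By Lemma 2.2 there is a $\lambda$ with $|\lambda|=1/2$ such that $g=f^{\lambda\mu}$ satisfies
$$
|g(A)|\ge|A|+\tfrac14c_0m\ge(1+c_1)m .
$$
The map $g$ is holomorphic on $E$ and on $\{|z|>R'\}$. By Lemma 2.1 it moves no point by more than $4C_0\sqrt m$. Since $A\subset B(R+6\sqrt m)$, we conclude that $g(A)\subset g(E)\cap B(R')$. $\square$

## §7. Proof of Theorem 2

The statement is invariant under conjugation by complex affine maps, so we may take $D=B(1)$. Put
$$
\tau=\frac1{200},\qquad \theta=(1+c_1)^{-1/2},
$$
and define the absolute constant $\eta_0$ by
$$
\frac{C_1\sqrt{\eta_0}}{1-\theta}=\tau .
$$
Note that $\eta_0<1$. We prove the theorem with $\eta=\eta_0/\pi$.

**Step 1. Inflating the complement.** Let $E_0=\mathbf C\setminus K$ and $R_0=\tau$. The number $m_0=|E_0\cap B(R_0)|$ is positive. This is the only place where we use that $K$ has empty interior.

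Given $E_j$, $R_j$ and $m_j=|E_j\cap B(R_j)|$, let $g_j$ be the map from Proposition 6.2, and put
$$
E_{j+1}=g_j(E_j),\qquad R_{j+1}=R_j+C_1\sqrt{m_j}.
$$
Then $m_{j+1}\ge(1+c_1)m_j$, so there is a first index $n\ge0$ with $m_n\ge\eta_0$. For $j<n$ we have $\sqrt{m_j}\le\theta^{\,n-1-j}\sqrt{\eta_0}$. Therefore
$$
C_1\sum_{j<n}\sqrt{m_j}\le\tau, \tag{7.1}
$$
however large $n$ may be.

Let $G=g_{n-1}\circ\cdots\circ g_0$, with $G$ the identity if $n=0$. This map is quasiconformal, is holomorphic off $K$, and carries $E_0$ onto $E_n$. By (7.1) we have $R_n\le2\tau$, and each partial composition $g_j\circ\cdots\circ g_0$ moves points by at most $\tau$. In particular
$$
\sup_{\mathbf C}|G(z)-z|\le\tau. \tag{7.2}
$$

If $|z|>3\tau$, all the successive images of $z$ have modulus greater than $2\tau$. Every $g_j$ is holomorphic in that region, so $G$ is holomorphic on $\{|z|>3\tau\}$. Also $G^{-1}(B(R_n))\subset B(3\tau)$ by (7.2), and hence
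$$
|G(B(3\tau)\setminus K)|\ge m_n\ge\eta_0. \tag{7.3}
$$

**Step 2. Cutting off.** Choose a smooth function $0\le\psi\le1$ with $\psi=1$ for $|z|\le1/2$, $\psi=0$ for $|z|\ge3/4$, and $|\nabla\psi|\le5$. Define
$$
\Phi(z)=z+\psi(z)\,\big(G(z)-z\big).
$$
If $|z|>1/3$, then $G$ is holomorphic on the disk of radius $1/4$ about $z$. Cauchy's estimate and (7.2) give $|G'(z)-1|\le4\tau$. So $\Phi$ is smooth on $\{|z|>1/3\}$, and there
$$
|\Phi_z-1|+|\Phi_{\bar z}|\le4\tau+5\tau<\frac1{10}. \tag{7.4}
$$

On $B(1/2)$ the map $\Phi$ equals the homeomorphism $G$. On $\{|z|>1/3\}$ it is a local diffeomorphism, by (7.4). Thus $\Phi$ is a local homeomorphism of $\mathbf C$. It is the identity outside a compact set, so it is proper and therefore a covering map. Since $\mathbf C$ is simply connected, $\Phi$ is a homeomorphism. It is quasiconformal on each of the two overlapping regions just considered, hence on $\mathbf C$.

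Property (1) holds by the choice of $\psi$, and property (3) is (7.4). Since $\Phi=G$ on $D'=B(1/2)$, the map $\Phi$ is holomorphic on $D'\setminus K$, and (7.3) gives
$$
|\Phi(D'\setminus K)|\ge\eta_0=\eta|D| .
$$
This is property (2). Theorem 2, and with it Theorem 1, is proved. $\square$
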